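\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\mgl}{\widetilde{GL}}
\newcommand{\half}{\tfrac12}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ov}{\overline}

\begin{document}
\title{Plancherel measures for coverings of $p$-adic symplectic and orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Plancherel measures attached to genuine supercuspidal representations of maximal Levi subgroups in the $n$-fold covers of $p$-adic symplectic and special orthogonal groups, for all $n$ and all $p$. We show that each of them is the product of a Siegel factor and of integral powers of Plancherel measures of covers of general linear groups, as Langlands' conjecture predicts. Local coefficients are replaced by congruences modulo auxiliary primes. In particular we extend to these covers M{\oe}glin's theorem on the half-integrality of supercuspidal reducibility points.
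\end{abstract}

\section{Introduction}

Langlands conjectured in \cite{Lang} that Plancherel measures are quotients of local $L$-functions. For supercuspidal inducing data, harmonic analysis shows that the Plancherel measure has the shape of such a quotient, \cite{Sil}, but it leaves the position of the poles, which are the points of reducibility, as unknown real numbers. The conjecture forces these numbers to be rational with prescribed denominators. Shahidi proved this for generic data using local coefficients, \cite{Sha90}. For arbitrary data on classical groups, half-integrality was part of the basic assumption of M{\oe}glin and Tadi\'c, \cite{MT}, and was established by M{\oe}glin, \cite{Mo}, by means of twisted endoscopy. On covering groups Whittaker models are not unique. Goldberg and Szpruch, \cite{GS}, overcame this for the principal series of the covers of $SL_2$ of degree prime to $p$. Here we treat all supercuspidal data on covers of symplectic and orthogonal groups of any rank.

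Let $F$ be a $p$-adic field containing $n$ distinct $n^{\rm th}$ roots of 1. We allow $p$ to divide $2n$. For a symplectic or quadratic space $V$ let $G(V)$ be $Sp(V)$ or $SO(V)$, and let $\widetilde G(V)$ be its inverse image in Matsumoto's $n$-fold cover of $SL(V)$. A genuine unitary supercuspidal representation of a maximal Levi subgroup has the form $\tau\otimes\sigma$, where $\tau$ lives on a cover of $GL_a(F)$ and $\sigma$ on a smaller group $\widetilde G(V_0)$. Put $\nu=|\det|$. Our main results, Theorems \ref{GL theorem} and \ref{main theorem}, state the following. There is a positive integer $r=r(\tau)$ such that the real points of reducibility of $\tau\nu^s\times\tau$ are $\pm 1/r$. For every $\sigma$ and every real $s$,
\begin{equation}\label{half integral}
\tau\nu^s\rtimes\sigma \text{ is reducible}\quad\Longrightarrow\quad s\in\frac1{2r}\,\Z .
\end{equation}
The class modulo $\frac1r\Z$ of a non-zero point of reducibility does not depend on $\sigma$. Moreover, if $\tau$ is invariant under the Weyl group, then
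\begin{equation}\label{main formula}
\mu(\tau\otimes\sigma,s)=c\,\mu(\tau\otimes\one,s)\prod_{\pm}\ \prod_{e\in\frac12\Z}\mu\Bigl(\tau^{\pm}\otimes\tau,\,s-\frac er\Bigr)^{m^\pm(e)} .
\end{equation}
Here $c>0$, $\mu(\tau\otimes\one,s)$ is the Plancherel measure for a Siegel parabolic subgroup, $\tau^\pm$ are the two invariant unramified twists of $\tau$, and the $m^\pm(e)$ are explicit integers. Each $\mu(\tau^\pm\otimes\tau,s)$ is the quotient of Euler factors given in \eqref{GL formula}.

For $n=1$ one has $r=1$, \cite{BZ}, and we obtain a proof of M{\oe}glin's theorem which uses no trace formula. For the double cover of $Sp(V)$ the result can be reduced to the linear case by the theta correspondence, \cite{GaSa}. For general $n$, principal series were studied further by Gao, Shahidi and Szpruch, \cite{GSS}, and Silberger's formula, with its unknown real parameters, was extended to covers by Flikkema and Solleveld, \cite{FS}. Reducibility for covers of general linear groups is the subject of \cite{KLZ} and, when $p\nmid n$, of \cite{Zou}. Kaplan has developed a doubling method for covers of symplectic groups, \cite{Kap}. When $n>2$ we know of no earlier result which gives even the rationality of the points in \eqref{half integral} for arbitrary $\tau$ and $\sigma$.

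The proof runs as follows. Modulo an auxiliary prime $\ell$, the twists of $\tau$ by the multiples of its own point of reducibility close up into a cycle. In Section \ref{cycles} we show that the representation induced from this cycle has a constituent which is not free over some finite $\ell$-group $D$. In Section \ref{mod l} we show that on such a constituent the integrals defining the Plancherel measure may be restricted to the fixed points of $D$, and that these fixed points do not involve $V_0$. This gives one congruence for almost every $\ell$. In Section \ref{results} a theorem of Schinzel turns these congruences into an identity. The only global argument, given in Section \ref{Siegel}, concerns the case $V_0=0$.

Restriction to fixed points is Brauer's idea. It was used for $p$-adic groups by Treumann and Venkatesh, \cite{TV}, and by Feng, \cite{Feng}, to construct functorial lifts in characteristic $\ell$. Plancherel measures modulo $\ell$ were studied by Dat, \cite{Dat}. The comparison of Plancherel measures through Eisenstein series goes back to Shahidi and to Mui\'c and Savin, \cite{MuSa}. We also need the analog for covers of a computation of Ol'shanski\u\i, which we give in an appendix.

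Our results may be viewed as a partial answer to the question of Gan and Gao, \cite{GG}, on a Langlands--Shahidi method for covering groups. They fall short of the full conjecture of Langlands: we do not construct Galois parameters, we do not show that $r$ divides $n$, as is expected, and our method does not apply to exceptional groups.

\section{Preparations}
\subsection{Basic notations}\label{basics}
Let $\varpi$ be a uniformizer of $F$ and let $q$ be the cardinality of the residue field. For a vector space $W$ let $\widetilde{SL}(W)$ be Matsumoto's extension of $SL(W)$ by $\mu_n$. If $W=W_1\oplus W_2$, then the inverse images of $SL(W_1)$ and $SL(W_2)$ commute with each other and are canonically isomorphic to $\widetilde{SL}(W_1)$ and $\widetilde{SL}(W_2)$. We embed $GL(X)$ in $SL(X\oplus X^*)$ and denote its inverse image by $\mgl(X)$, or by $\mgl_N$ if $X=F^N$. We write $\mgl{}_N^1$ for the kernel of $\nu$. We fix a lift $\zeta\in\mgl_N$ of the scalar $\varpi^n$. It is central.

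We write $V=X\oplus V_0\oplus X^*$ with $X$ and $X^*$ isotropic, and we assume that $V_0$ is not a hyperbolic quadratic plane. All representations are genuine with respect to a fixed embedding of $\mu_n$ in $\C^*$, and supercuspidal representations are irreducible. Since the blocks of a Levi subgroup commute in the cover, its irreducible representations are tensor products. We use the symbols $\times$ and $\rtimes$ for normalized parabolic induction. The geometric lemma, Jacquet's lemma and Casselman's criterion hold for covers, see \cite{BJ}.

The cover splits canonically over unipotent subgroups. It also splits canonically over sufficiently deep congruence subgroups, by sending $\exp(Y)$ to the $n^{\rm th}$ power of any lift of $\exp(Y/n)$. These splittings are compatible with each other and with conjugation, and we suppress them.

\subsection{Plancherel measures}\label{Plancherel}
Let $P=LN$ be the stabilizer of $X$, either in $G(V)$ or in $GL(X\oplus X')$, and let $\ov P=L\ov N$ be the opposite parabolic subgroup. Let $\pi=\rho\otimes\sigma$ be a representation of $\widetilde L$, where $\rho$ is induced from a supercuspidal representation of a Levi subgroup of $\mgl(X)$ and $\sigma$ is supercuspidal. Put $\pi_s=\rho\nu^s\otimes\sigma$. The composition of the standard intertwining operators
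$$J_{\ov P|P}(\pi_s)\circ J_{P|\ov P}(\pi_s)=j(\pi,s)\Id,\qquad J_{P|\ov P}(\pi_s)f(g)=\int_N f(ug)\,du,$$
defines a rational function $j(\pi,s)$ of $q^{-s}$, and $\mu(\pi,s)=j(\pi,s)^{-1}$. Haar measures are chosen so that the volumes of open pro-$p$ subgroups are powers of $p$. When $V_0=0$ we write $j_0(\rho,s)$ for $j(\pi,s)$.

Suppose that $\pi$ is unitary and supercuspidal. We use Silberger's formula, proven for covers in \cite{FS}, in the following form.
\begin{itemize}
\item[(S1)] The poles of $j(\pi,s)$ are double. They occur only at imaginary points $s_1$ for which $\pi_{s_1}$ is fixed by an element $w\notin L$ of the normalizer of $L$.
\item[(S2)] To each pole $s_1$ correspond two simple zeros $s_1\pm s_0$ with $s_0>0$. There are no other zeros. The zeros are the points of reducibility off the imaginary axis.
\item[(S3)] $j(\pi,s)$ has finite positive limits as $\operatorname{Re}(s)\to\pm\infty$.
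\end{itemize}

From now on $\tau$ is a unitary supercuspidal representation of $\mgl_a$, and $t$ is the number of unramified characters $\chi$ with $\tau\chi\simeq\tau$. All the functions $j(\tau\otimes\sigma,s)$ are rational in
$$x=q^{-ts}.$$
We show in the appendix that $j(\tau\otimes\tau,s)$ has a pole at $s=0$. Thus there is a real number $s_\tau>0$ such that, with $Q=q^{ts_\tau}$,
\begin{equation}\label{GL formula}
j(\tau\otimes\tau,s)=c\,\frac{(1-Q^{-1}x)(1-Q^{-1}x^{-1})}{(1-x)(1-x^{-1})}.
\end{equation}
If $\tau'$ is a supercuspidal representation of some $\mgl_b$ which is not an unramified twist of $\tau$, then $j(\tau\otimes\tau',s)$ is constant.

Observe that $\mgl(X)$ and $\mgl(X^*)$ are the same group. Let $\tau^*$ be $\tau$ regarded as a representation of the latter. For $\rho=\tau\nu^{s_1}\times\cdots\times\tau\nu^{s_k}$ the product formula, \cite{Li}, reads
\begin{align}
j(\rho\otimes\tau,s)&=c\prod_i j(\tau\otimes\tau,s+s_i),\label{product A}\\
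j(\rho\otimes\sigma,s)&=c\prod_i j(\tau\otimes\sigma,s+s_i)\prod_{i<i'}j(\tau\otimes\tau^*,2s+s_i+s_{i'}),\label{product BC}
\end{align}
in the general linear case and in the classical case respectively. In both formulas $c$ is a power of $p$.

\subsection{Generalized Steinberg representations}
Put $\tau_i=\tau\nu^{is_\tau}$. The representation $\tau_{i+1}\times\tau_i$ has a subrepresentation whose Jacquet module is $\tau_{i+1}\otimes\tau_i$. Inducing these, we get $k-1$ subrepresentations of $\tau_{k-1}\times\cdots\times\tau_0$. Let $\St_k$ be their intersection. The Jacquet module of type $(a,\dots,a)$ of the full induced representation is multiplicity free. Hence that of $\St_k$ is $\tau_{k-1}\otimes\cdots\otimes\tau_0$. It follows that $\St_k$ is irreducible and essentially square integrable, and that it is fixed by exactly $t$ unramified characters.

\begin{lem}\label{elliptic}
For every $m\in t\Z$, the character of $\St_k$ is non-zero at some regular elliptic element $g$ with $\val\det g=m$.
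\end{lem}
\begin{proof}
Let $\delta$ be a unitary twist of $\St_k$, and let $\chi$ run over the unramified characters which are trivial on $\zeta$. We use the orthogonality relations for square integrable characters, which follow from the local trace formula for covers, \cite[Section 5]{Li}, as in \cite[Section 6]{Art}. They state that the elliptic inner product of the characters of $\delta\chi$ and $\delta$ vanishes unless $\delta\chi\simeq\delta$, and is positive in that case. Apply Fourier inversion in $\chi$. The contribution to the elliptic norm of $\delta$ of the elements with $\val\det g\equiv m$ modulo $\val\det\zeta$ is a positive multiple of $\sum_{\chi^t=1}\chi(\varpi)^{-m}=t$.
\end{proof}

\section{The Siegel parabolic subgroup}\label{Siegel}
\begin{prop}\label{Siegel prop}
Every zero of $j_0(\tau,s)$ satisfies $|\operatorname{Re}(s)|\in\{\half s_\tau,\,s_\tau\}$.
\end{prop}
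\begin{proof}
Denote by $j_B$, $j_C$ and $j_D$ the functions attached to $\tau$ in the covers of the split groups $SO_{2a+1}$, $Sp_{2a}$ and $SO_{2a}$, and put $j_A(s)=j(\tau\otimes\tau^*,2s)$. We claim that, up to constants,
\begin{align}
j_A&=j_B\,j_D &&\text{if } 4\nmid n,\label{id1}\\
j_A&=j_C\,j_{D'} &&\text{if $n$ is even},\label{id2}\\
j_C&=j_D\cdot j(\tau\otimes\tau',\cdot) &&\text{if $n$ is odd}.\label{id3}
\end{align}
Here $\tau'$ is a unitary representation of $\mgl_1$, and $D'$ refers to another cover of $SO_{2a}$, with $D'=D$ if $4\mid n$. By (S1) and (S2) the zeros of one factor are not cancelled by the poles of another. Thus the proposition follows from the claim and \eqref{GL formula}.

We first compare unramified factors. Put $d=n/\gcd(n,2)$. The quadratic form attached to the cover is $\mathcal Q(\sum y_ie_i)=\sum y_i^2$. For a root $\alpha$ let $\widetilde h_\alpha$ be Steinberg's lift of the coroot, and put
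$$n_\alpha=\frac n{\gcd(n,\mathcal Q(\alpha^\vee))},\qquad \alpha^*=n_\alpha\alpha^\vee,\qquad z_\alpha(y)=\widetilde h_\alpha(y^{n_\alpha}).$$
Then $z_\alpha$ is a homomorphism into the center of the covering torus. Conjugating $z_\beta$ by a representative of the reflection $s_\alpha$ and using Steinberg's relations gives
\begin{equation}\label{reflection}
z_{s_\alpha\beta}=z_\beta\,z_\alpha^{\,k}\qquad\text{if } s_\alpha(\beta^*)=\beta^*+k\alpha^*.
\end{equation}
Consider an unramified principal series over a local field whose residue field has cardinality $q_v$ prime to $n$. Let $t_\alpha$ be the scalar by which $z_\alpha(\varpi_v)$ acts on the inducing representation, the twist by $\nu^s$ included. By the Gindikin--Karpelevich formula, \cite[Theorem 12.1]{Mc}, \cite{Gao}, the intertwining operator acts on the spherical vector by the product, over the roots in $N$, of
$$\frac{1-q_v^{-1}t_\alpha}{1-t_\alpha}.$$

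We have $(e_i\pm e_k)^*=d(e_i\pm e_k)$. Let $\alpha_i$ be the positive root proportional to $e_i$. In type $B$ with $4\nmid n$, and in type $C$ with $n$ even, we have $\alpha_i^*=2de_i$. In these cases \eqref{reflection} gives $t_{e_i+e_k}=t_{\alpha_i}t_{e_k-e_i}$. Apply this in the group of rank $2a$ of the same type, with the same representation on two blocks $\mgl_a$ whose coordinates are $e_i$ and $e_i'$. The pole found in the appendix, in the case $a=1$, shows that $t_{e_k'-e_k}=1$. Therefore
$$t_{e_i+e_k'}=t_{e_i+e_k}\quad(i\ne k),\qquad t_{e_i+e_i'}=t_{\alpha_i}.$$
The roots $e_i+e_k'$ are the ones which contribute to $j_A$. This proves the analog of \eqref{id1} for Gindikin--Karpelevich factors.

It also proves the analog of \eqref{id2}, provided that $D'$ has the same $\mgl_a$ and the same homomorphisms $z_{e_i+e_k}$ as the cover of $Sp_{2a}$. Such a cover exists. Indeed, by \cite{BD} a cover of a split group is given by its restriction to the torus together with arbitrary lifts of the simple coroots. We take these from $Sp_{2a}$ and use \eqref{reflection}. The root subgroups for $e_i+e_k$ in $SO_{2a}$ and in $Sp_{2a}$ differ by the sign of one matrix entry. Hence their homomorphisms $z_{e_i+e_k}(y)$ differ by the power $(y,-1)_n^d$ of the Hilbert symbol, which is trivial if $n$ is odd or $4\mid n$. Finally, if $n$ is odd, all symbols are trivial on $n^{\rm th}$ powers and $\alpha_i^*=ne_i$ in type $C$. Thus $t_{\alpha_i}=t_{e_i-e_0}$, where $e_0$ is the coordinate of a block $\mgl_1$ which carries a representation trivial on the canonical lifts of the $n^{\rm th}$ powers. This proves the analog of \eqref{id3}.

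Now choose a number field containing $\mu_n$ whose completion at a place $v_0$ is $F$. All our covers are defined over it. By the usual construction with Poincar\'e series, some unitary unramified twist of $\tau$ is the component at $v_0$ of a genuine cuspidal representation $\Pi$ of the adelic $\mgl_a$. For \eqref{id3} we also fix a genuine automorphic representation of $\mgl_1$ which is trivial on the lifts of the $n^{\rm th}$ powers, and let $\tau'$ be its component at $v_0$.

Let $R(\Pi_v,s)$ be the quotient of the two sides of the identity to be proven, formed at the place $v$. Let $S\ni v_0$ be a finite set of places, containing the archimedean ones and those dividing $n$, outside of which everything is unramified. The global intertwining operators for $P$ and $\ov P$ are inverse to each other, \cite[IV.1.10]{MW}. The Euler products outside $S$ cancel by the previous paragraphs. Hence $\prod_{v\in S}R(\Pi_v,s)$ is constant.

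Let $\ell$ be a large prime. By the Grunwald--Wang theorem there is a Hecke character $\chi$ of order $\ell$ which is unramified and non-trivial at $v_0$ and trivial at the other places of $S$. Apply the last statement to $\Pi\otimes\chi$, enlarging $S$. At the places where $\chi$ ramifies, the character by which $z_\alpha$ acts has a ramified square for every root $\alpha$ in $N$. By (S1) and the product formula, $R$ is constant at these places. We conclude that $R(\Pi_{v_0}\otimes\chi_{v_0},s)/R(\Pi_{v_0},s)$ is constant. So the finite set of zeros and poles of $R(\Pi_{v_0},s)$ in the variable $q^{-s}\in\C^*$ is invariant under a rotation of order $\ell$. As $\ell$ is arbitrarily large, this set is empty. By (S3) the claim follows.
\end{proof}

\section{Congruences}\label{mod l}
In this section $\ell$ is a prime which does not divide $2np$. We fix a place of $\ov\Q\subset\C$ above $\ell$. The words integral and unit refer to this place, and a bar over a representation or a function denotes reduction to $\Fl$. For generalities on representations over $\Fl$ see \cite{Vig}.

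\subsection{Finite $\ell$-subgroups}
We call an admissible representation $\kappa$ of $\mgl_N$ over $\Fl$ \emph{$\ell$-free} if it is free over $\Fl[D]$ for every finite $\ell$-subgroup $D$ of $\mgl_N$. If it is not, a \emph{test group} for $\kappa$ is a finite $\ell$-subgroup $D$ which is minimal among those over which $\kappa$ is not free.

Let $D$ be a test group and let $U$ be an open pro-$p$ subgroup normalized by $D$. Then $W=\kappa^U$ is a direct summand of the $D$-module $\kappa$. If $U$ is small enough, $W$ is free over the proper subgroups of $D$ but not over $D$. For $A,B\in\operatorname{End}(W)$ write $A\sim B$ if
$$A-B=\sum_{g\in D}gCg^{-1}\quad\text{for some } C\in \operatorname{End}(W).$$
By Higman's criterion, $\Id\not\sim0$. A $D$-endomorphism which factors through a free $D$-module is $\sim0$. Since $\operatorname{End}(W)$ is free over the proper subgroups of $D$, we also have
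\begin{equation}\label{localization}
\sum_{y\in Y}A_y\sim\sum_{y\in Y^D}A_y
\end{equation}
for every finite $D$-set $Y$ and every equivariant map $y\mapsto A_y\in\operatorname{End}(W)$. We shall often take $Y=N_1/N_0$, where $N_1$ is a pro-$p$ group. Then $Y^D=N_1^D/N_0^D$, because $\ell\neq p$.

\begin{lem}\label{no fixed vectors}
Let $D$ be a test group for $\kappa$. Suppose that every Jacquet module of $\kappa$ with respect to a maximal parabolic subgroup is free over the finite $\ell$-subgroups of the first block. Then $D$ fixes no non-zero vector of $F^N$. Consequently, all the $D$-stable lattices in $F^N$ have the same volume modulo $\ell$, and $\nu\equiv1$ on the centralizer of $D$. In particular $q^N\equiv1$.
\end{lem}
\begin{proof}
Write $F^N=W_1\oplus W_0$ as $D$-modules, where $W_0$ is the space of fixed vectors, and suppose that $W_0\neq0$. As $D\ne1$, we have $W_1\neq0$ and $D\subset\mgl(W_1)$. The unipotent radical $N'=\operatorname{Hom}(W_0,W_1)$ has no non-trivial fixed point under $D$. Let $U$ be a deep principal congruence subgroup of a $D$-stable lattice, and put $N_0=N'\cap U$. We write $e_K$ for the averaging operator over a pro-$p$ group $K$.

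By Jacquet's lemma, $\kappa^U$ maps onto the space of vectors of $\kappa_{N'}$ fixed by the Levi part of $U$. This space is free over $D$. If $N_1\supset N_0$ is a large $D$-stable compact subgroup of $N'$, then $e_{N_1}$ kills the kernel of this map. Thus $e_Ue_{N_1}\sim0$ on $\kappa^U$. On the other hand, \eqref{localization} gives
$$[N_1:N_0]\,e_Ue_{N_1}=\sum_{u\in N_1/N_0}e_U\kappa(u)\sim\Id.$$
This contradiction proves the first assertion.

If $\Lambda'\subset\Lambda$ are $D$-stable lattices, then $D$ has just one fixed point on $\Lambda/\Lambda'$, so $[\Lambda:\Lambda']\equiv1$. The remaining assertions follow.
\end{proof}

\subsection{Cuspidal representations}
A representation is cuspidal if its proper Jacquet modules vanish. In this case the function $g\mapsto e_U\kappa(g)v$ has compact support on $\mgl{}_N^1$ for all $U$ and $v$.

\begin{lem}\label{cuspidal}
Let $\kappa$ be an irreducible cuspidal representation of $\mgl_N$ over $\Fl$.\\
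1. If $\kappa$ is $\ell$-free, then it is not a subquotient of a properly induced representation.\\
2. If $\kappa$ is not $\ell$-free, then $\kappa\nu\simeq\kappa$.
\end{lem}
\begin{proof}
Fix a large integer $e$. For a vertex $[\Lambda]$ of the building of $PGL_N(F)$ put $U_\Lambda=1+\varpi^e\operatorname{End}(\Lambda)$. For a facet $f$ let $U_f$ be the product of the groups attached to its vertices, and put $e_f=e_{U_f}$. These idempotents form a consistent system in the sense of Meyer and Solleveld. The cover does not affect this, since the splittings of Section \ref{basics} are compatible. By \cite[Theorem 2.12]{MS}, the sum of $(-1)^{\dim f}e_f$ over a finite convex subcomplex is a projection onto the sum of the images of the idempotents of its vertices. For large $e$ the images attached to all the vertices span $\kappa$, and by cuspidality each vector is killed by almost all the $e_f$. Therefore
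\begin{equation}\label{resolution}
\sum_f(-1)^{\dim f}e_f=\Id\quad\text{on }\kappa.
\end{equation}

1. Let $K_f$ be the stabilizer of $f$ in $\mgl{}_N^1$. A Sylow $\ell$-subgroup of $K_f/U_f$ lifts to $K_f$, so $\kappa^{U_f}$ is a projective $K_f/U_f$-module. Hence $e_f=\sum_{g\in K_f/U_f}gA_fg^{-1}$ for some $A_f=e_fA_fe_f$. There are finitely many orbits of facets. Thus \eqref{resolution} yields an operator $A$ of finite rank, invariant on both sides under an open subgroup, such that
$$\int_{\mgl{}_N^1}gAg^{-1}\,dg=\Id.$$
Given a smooth representation $\kappa'$ and a surjection $\kappa'\to\kappa$, lift $A$ to a similar map $\kappa\to\kappa'$ and integrate its conjugates. This gives a section which commutes with $\mgl{}_N^1$. So if $\kappa$ were a subquotient of a properly induced representation, it would embed in it over $\mgl{}_N^1$. By Frobenius reciprocity this contradicts cuspidality.

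2. Let $D$ be a test group. Lemma \ref{no fixed vectors} applies to it. Since $q^N\equiv1$, the volume of a lattice modulo $\ell$ is a function on the vertices. We normalize it to be $1$ on the $D$-stable lattices. Let $m(f)$ be its common value on the vertices of $f$ if there is one, and put $m(f)=0$ otherwise. Then $m(gf)=\nu(g)m(f)$, so
$$Z=\sum_f(-1)^{\dim f}m(f)\,e_f$$
satisfies $gZg^{-1}=\nu(g)^{-1}Z$. As $D\subset\mgl{}_N^1$, the vertices of a facet fixed by $D$ are classes of $D$-stable lattices. Thus $m(f)=1$ for such facets. By \eqref{localization} and \eqref{resolution}, $e_UZe_U\sim\Id$ on $\kappa^U$. Hence $Z\ne0$.
\end{proof}

\subsection{Reduction to fixed points}
Assume that $\tau$ and $\sigma$ have central characters of finite order. Then they are defined over a number field, and they contain stable lattices, given by the vectors with integral matrix coefficients. Let $\rho=\tau\nu^{s_1}\times\cdots\times\tau\nu^{s_k}$, where the $q^{s_i}$ are algebraic and are units, and put $\pi=\rho\otimes\sigma$. We allow both cases of Section \ref{Plancherel}. In the general linear case we take $\sigma=\tau$. Put $z=q^{-s}$.

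Let $K=\ov N_0K_LN_0$ be a deep congruence subgroup, with $K_L=U\times U_0$ and $\sigma^{U_0}\ne0$. We give $N_0$ and $\ov N_0$ volume $1$, and put $N_h=\zeta^{-h}N_0\zeta^h$ and $\ov N_h=\zeta^h\ov N_0\zeta^{-h}$. Define a function $\Phi$ with values in $\operatorname{End}(\pi^{K_L})[z^{\pm1}]$ by
$$\Phi(\ov u\,l\,u)=\delta_P^{-1/2}(l)\,e_{K_L}\pi_s(l)e_{K_L}\qquad(\ov u\in\ov N,\ l\in\widetilde L,\ u\in N_0),$$
and by $\Phi=0$ elsewhere. For $v\in\pi^{K_L}$ we have $\Phi(g)v=e_{K_L}f_v(g)$, where $f_v$ is the $K$-invariant vector of the representation induced from $\ov P$ which is supported on $\ov PK$ and has $f_v(1)=v$. Put
$$Y_{h,h'}=\int_{\ov N_{h'}}\int_{N_h}\Phi(u\ov u)\,du\,d\ov u .$$
This integral is a finite sum.

\begin{lem}\label{truncation}
There is a polynomial $R(T)=\sum_iR_iT^i$, which is a product of factors $T-bz^m$ with $b$ a unit and $m\neq0$, such that
\begin{equation}\label{finite formula}
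R(1)^2\,j(\pi,s)\Id=\sum_{i,i'}R_iR_{i'}\,Y_{h+i,\,h'+i'}
\end{equation}
whenever $h'$ is large and $h$ is large in terms of $h'$. The same then holds for any multiple of $R$.
\end{lem}
\begin{proof}
We follow the proof of the rationality of intertwining operators, \cite[IV.1]{Wal}, working over $\C[z^{\pm1}]$. Let $f$ be a vector of the representation induced from $\ov P$. Then
$$\int_{N_h}(\zeta^if)(u)\,du=\theta^i\int_{N_{h+i}}f(u)\,du,\qquad\theta=(\delta_P^{1/2}\pi_s)(\zeta).$$
Consider the quotient of the Jacquet module along $N$ by the image of the functions supported on $\ov PN$. By the geometric lemma, $\theta^{-1}\zeta$ is annihilated on this quotient by a polynomial $R$ of the stated form. Indeed, in every exponent of the quotient at least one factor $\tau\nu^{s+s_i}$ has left the block $GL(X)$ or has been replaced by its Weyl conjugate, which changes the power of $z$.

Thus $R(\theta^{-1}\zeta)f$ is the sum of a function supported on $\ov PN$ and a vector with zero image in the Jacquet module. Its integral over $N_h$, which equals $\sum_iR_i\int_{N_{h+i}}f$, is therefore constant for large $h$. In the range of convergence this constant is $R(1)J_{P|\ov P}f(1)$. The same argument applies to $J_{\ov P|P}$, and we take the product of the two polynomials. To conclude, evaluate $J_{\ov P|P}J_{P|\ov P}f_v$ at $1$. For fixed $h'$ only finitely many translates of $f_v$ occur.
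\end{proof}

In particular $j(\pi,s)$ has algebraic coefficients. Since $R(1)$ has non-zero reduction, the reduction $\ov j(\pi,s)\in\Fl(z)$ is defined.

\begin{prop}\label{congruence}
Suppose that some subquotient $\kappa$ of $\ov\rho$ has a test group $D$ with no non-zero fixed vector in $X$. Then, up to non-zero constants,
$$\ov j(\rho\otimes\tau,s)=1,\qquad \ov j(\rho\otimes\sigma,s)=\ov j_0\bigl(\rho,s-\tfrac\epsilon2\bigr).$$
In the second formula $\sigma$ is any supercuspidal representation of $\widetilde G(V_0)$, and $\epsilon\in\{0,1\}$ is the parity of $\dim V_0$.
\end{prop}
\begin{proof}
Choose $K$ to be small and normalized by $D$. The values of $\Phi$ are given by integral elements of the Hecke algebra of $\widetilde L$. Hence \eqref{finite formula} holds on $W=\kappa^U\otimes\ov\sigma^{U_0}$. This module is free over the proper subgroups of $D$ and is not free over $D$. We apply the relation $\sim$ to each coefficient of a Laurent polynomial in $z$.

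The function $\Phi$ is equivariant under conjugation by $D$. Write $Y_{h,h'}$ as a sum over the cosets of small $D$-stable open normal subgroups $N'\subset N_h$ and $\ov N'\subset\ov N_{h'}$. We have $[N_0:N']\equiv[N_0^D:N'^D]$, and likewise for $\ov N$. So \eqref{localization} gives
\begin{equation}\label{fixed integral}
Y_{h,h'}\sim\int_{\ov N_{h'}^D}\int_{N_h^D}\Phi(u\ov u)\,du\,d\ov u,
\end{equation}
where $N_0^D$ and $\ov N_0^D$ have volume $1$.

In the general linear case $N=\operatorname{Hom}(X',X)$, so $N^D$ and $\ov N^D$ are trivial. Thus $Y_{h,h'}\sim\Id$. Since $\Id\not\sim0$, the first formula follows from \eqref{finite formula}.

In the classical case let $H=G(X\oplus X^*)$, the subgroup of $G(V)$ which fixes $V_0$ pointwise. The quotient $N/(N\cap H)$ is $\operatorname{Hom}(V_0,X)$. Therefore $N^D$ and $\ov N^D$ lie in $H$. If an element $u\ov u$ in \eqref{fixed integral} belongs to $\ov NLN$, then by uniqueness its three components lie in $H$ and commute with $D$. In particular its Levi component $l$ belongs to $\mgl(X)$, and $\nu(l)\equiv1$ as in Lemma \ref{no fixed vectors}. On $GL(X)$ we have $\delta_P=\delta_{P\cap H}\,\nu^{\dim V_0}$.

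It follows that the right side of \eqref{fixed integral} is the corresponding integral for $H$ and $K\cap H$, evaluated at $s-\epsilon/2$ and tensored with the identity of $\ov\sigma^{U_0}$. Now use \eqref{finite formula} for $G(V)$ and for $H$, with a common polynomial $R$. We obtain
$$R(1)^2\Bigl(\ov j(\rho\otimes\sigma,s)-\ov j_0\bigl(\rho,s-\tfrac\epsilon2\bigr)\Bigr)\Id\sim0,$$
and the second formula follows.
\end{proof}

\section{Cycles of supercuspidal representations}\label{cycles}
We continue to assume that the central character of $\tau$ has finite order. By Lemma \ref{truncation} the number $Q$ is algebraic. Fix a number field $E$ which contains $p^{1/2}$, $q^{s_\tau/2}$ and $\mu_t$, and over which $\tau$ and the constituents of its restriction to $\mgl{}_a^1$ are defined. Let $\lambda$ be a prime of $E$, of residual characteristic $\ell$, extended to a place of $\ov\Q$.

We discard finitely many $\lambda$. We may then assume that $\ell\nmid2anp$, that $q^{s_\tau}$ and the constant in \eqref{GL formula} are units, and that $Q\not\equiv1$. The restriction of $\tau$ to $\mgl{}_a^1$ is a sum of $t$ inequivalent irreducible representations with compactly supported matrix coefficients. We assume that their formal degrees are units. Schur's orthogonality relations may then be reduced modulo $\lambda$, and they show that the reductions of these representations are irreducible, inequivalent and projective, see \cite[I.7]{Vig}. Consequently:
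\begin{itemize}
\item $\ov\tau$ is irreducible and cuspidal;
\item $\ov\tau$ is fixed by an unramified character $\chi$ if and only if $\chi^t=1$;
\item there are no extensions between inequivalent unramified twists of $\ov\tau\otimes\cdots\otimes\ov\tau$.
\end{itemize}

Let $k\geq2$ be the order of $Q$ modulo $\lambda$. It is prime to $\ell$. The representations $\ov\tau_i$, $i\in\Z/k\Z$, are well defined and inequivalent. For a non-empty subset $A$ of $\Z/k\Z$, let $\mathcal S(A)$ be the set of irreducible subquotients of the products of the $\ov\tau_i$, $i\in A$, taken in any order.

\begin{lem}\label{proper subsets}
If $A\neq\Z/k\Z$ then every member of $\mathcal S(A)$ is $\ell$-free.
\end{lem}
\begin{proof}
Let $A$ be a minimal set for which some $\kappa\in\mathcal S(A)$ is not $\ell$-free. By the geometric lemma and the minimality of $A$, Lemma \ref{no fixed vectors} applies to $\kappa$. By Proposition \ref{congruence} and \eqref{product A}, the product $\prod_{i\in A}\ov j(\tau\otimes\tau,s+is_\tau)$ is constant. By \eqref{GL formula}, its divisor in the variable $x$ is
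$$\sum_{i\in A}\bigl([Q^{i+1}]+[Q^{i-1}]-2[Q^i]\bigr).$$
Thus the characteristic function of $A$ is harmonic on the cycle $\Z/k\Z$. Hence it is constant.
\end{proof}

Regard $\Z/k\Z$ as a cycle whose $i^{\rm th}$ edge joins $i$ to $i+1$. Removing a non-empty set $C$ of edges breaks it into $|C|$ arcs. To the arc $\{i,\dots,i+b-1\}$ attach the representation $\St_b\nu^{is_\tau}$, where $0\le i<k$. Let $I_C$ be the product of the representations attached to the arcs, in some order. Define a virtual representation of $\mgl_{ak}$ by
$$\Sigma=\sum_{C\neq\emptyset}(-1)^{|C|}I_C .$$
The $k$ terms with $|C|=1$ are unramified twists of $\St_k$. The other terms are properly induced, so their characters vanish at regular elliptic elements.

\begin{lem}\label{Sigma cuspidal}
Every irreducible representation which occurs in $\ov\Sigma$ with non-zero multiplicity is cuspidal.
\end{lem}
\begin{proof}
An ordering $o$ of $\Z/k\Z$ gives a tensor product $\ov\tau_o$ of the $\ov\tau_i$. Let $B(o)$ be the set of edges $i$ such that $i$ precedes $i+1$. It is neither empty nor full. By the geometric lemma, $\ov\tau_o$ occurs in the Jacquet module of $\ov{I_C}$ once if $B(o)\subset C$, and not at all otherwise. Since $\sum_{C\supset B(o)}(-1)^{|C|}=0$, the Jacquet module of $\ov\Sigma$ of type $(a,\dots,a)$ vanishes.

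By Lemmas \ref{proper subsets} and \ref{cuspidal}, $\mathcal S(A)$ has no cuspidal member when $1<|A|<k$. By induction, the Jacquet module of any non-cuspidal $\kappa\in\mathcal S(\Z/k\Z)$ contains some $\ov\tau_o$. As there are no extensions between the various $\ov\tau_o$, it has $\ov\tau_o$ as a quotient. So $\kappa$ embeds in the representation induced from $\ov\tau_o$, in whose Jacquet module $\ov\tau_o$ occurs once. Thus $\kappa$ is determined by $o$. Hence the Jacquet modules of the non-cuspidal members of $\mathcal S(\Z/k\Z)$ are linearly independent, and the lemma follows.
\end{proof}

\begin{prop}\label{defect}
1. Some member of $\mathcal S(\Z/k\Z)$ has a test group with no non-zero fixed vector.\\
2. $q^{tk}\equiv1$ modulo $\ell$.
\end{prop}
\begin{proof}
1. By Lemmas \ref{no fixed vectors} and \ref{proper subsets} it is enough to find a member which is not $\ell$-free. Suppose that there is none. Then $\ov\Sigma=0$, by Lemmas \ref{cuspidal} and \ref{Sigma cuspidal}. Let $K'$ be a compact open subgroup of $\mgl_{ak}$ and let $U$ be an open normal pro-$p$ subgroup of $K'$. Each $\ov{I_C}^{\,U}$ is a projective $K'/U$-module. Hence the character of $I_C^U$ vanishes at the $\ell$-singular elements of $K'/U$. At the $\ell$-regular elements it is the Brauer character of the reduction. Thus $\Sigma^U=0$ as a virtual representation of $K'/U$.

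It follows that the character of $\Sigma$ vanishes at all regular compact elements. At a regular elliptic element with $\val\det g=0$, however, it equals $-k$ times the character of $\St_k$. This contradicts Lemma \ref{elliptic}.

2. Suppose that $q^{tk}\not\equiv1$, and let $g$ be a regular elliptic element with $\val\det g=tk$. The residue degree of the field $F[g]$ divides $tk$. Hence the pro-order of the group of units of $F[g]$ is prime to $\ell$.

Twist each $I_C$ by an unramified character congruent to $1$, so that $\zeta$ acts on it by a root of unity of order prime to $\ell$. Call the new virtual representation $\Sigma'$. Its reduction is still $\ov\Sigma$. If $U$ is a small open pro-$p$ subgroup normalized by $g$, then $g$ acts on the $U$-fixed vectors of each term of $\Sigma'$ with finite order prime to $\ell$. Thus the character of $\Sigma'$ at $g$ is the Brauer trace of $g$ on $\ov\Sigma^{\,U}$.

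By Lemmas \ref{Sigma cuspidal} and \ref{cuspidal}, every $\kappa$ which occurs in $\ov\Sigma$ satisfies $\kappa\nu\simeq\kappa$. So the eigenvalues of $g$ on $\kappa^U$ are permuted by multiplication by $\nu(g)\not\equiv1$. Hence the character of $\Sigma'$ vanishes at $g$.

The terms of $\Sigma'$ with $|C|=1$ are $\St_k\chi_i$, $0\le i<k$, where $\chi_i/\chi_0$ has finite order prime to $\ell$ and is congruent to $\nu^{is_\tau}$. Since $\nu(g)^{s_\tau}=Q^{-k}\equiv1$, all the values $\chi_i(g)$ are equal. We conclude that the character of $\St_k$ vanishes at $g$. As $g$ was arbitrary, this contradicts Lemma \ref{elliptic}.
\end{proof}

\section{Reducibility results}\label{results}
We need two theorems of Schinzel. Let $\alpha$ and $\beta$ be non-zero elements of a number field $E$.
\begin{itemize}
\item[(N1)] If $\beta$ is congruent to a power of $\alpha$ modulo almost every prime of $E$, then $\beta\in\alpha^\Z$, \cite[Theorem 2]{Sch75}.
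\item[(N2)] If $\alpha$ is not a root of unity, then every sufficiently large integer is the order of $\alpha$ modulo some prime of $E$, \cite{Sch74}.
\end{itemize}

\begin{thm}\label{GL theorem}
Let $\tau$ be a genuine unitary supercuspidal representation of $\mgl_a$. There is a positive integer $r=r(\tau)$ such that, for real $s$, the representation $\tau\nu^s\times\tau$ is reducible if and only if $s=\pm1/r$.
\end{thm}
\begin{proof}
After an unramified twist we may assume that the central character of $\tau$ has finite order. By Proposition \ref{defect}, for almost all $\lambda$ the order of $q^t$ modulo $\lambda$ divides that of $Q$. Hence $q^t$ is congruent to a power of $Q$. By (N1), $q^t=Q^r$ for some integer $r$. That is, $s_\tau=1/r$.
\end{proof}

Let $\sigma$ be a genuine supercuspidal representation of $\widetilde G(V_0)$. Its central character has finite order, since the center of this group is compact. Define $u(\tau,\sigma)=rs_0$ if $\tau\nu^{s_0}\rtimes\sigma$ is reducible for some $s_0>0$, and $u(\tau,\sigma)=0$ otherwise. By (S2) this is well defined. Fix a non-degenerate subspace $V_0'\subset V_0$ of even codimension and of dimension at most $1$. Let $\one$ be the genuine character of $\widetilde G(V_0')=\mu_n$.

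Let $w\notin L$ be an element of $G(V)$ which normalizes $L$. If there is no such $w$, or if no unramified twist of $\tau$ is $w$-invariant, then $\mu(\tau\otimes\sigma,s)$ and $\mu(\tau\otimes\one,s)$ are constant. If $\tau^w\simeq\tau$, the $w$-invariant unramified twists of $\tau$ are $\tau^+=\tau$ and $\tau^-=\tau\nu^{\pi\sqrt{-1}/(t\log q)}$. They correspond to $x=\pm1$.

\begin{thm}\label{main theorem}
Let $\tau$ and $\sigma$ be genuine unitary supercuspidal representations of $\mgl_a$ and $\widetilde G(V_0)$.\\
1. $u(\tau,\sigma)\in\half\Z$. Thus \eqref{half integral} holds.\\
2. $u(\tau,\sigma)\equiv u(\tau,\one)$ modulo $\Z$.\\
3. If $\tau^w\simeq\tau$ then \eqref{main formula} holds with
$$m^\pm(e)=\max\bigl(u(\tau^\pm,\sigma)-|e|,\,0\bigr)-\max\bigl(u(\tau^\pm,\one)-|e|,\,0\bigr)$$
for $e\in u(\tau^\pm,\one)+\Z$, and with $m^\pm(e)=0$ for the other $e$.
\end{thm}
\begin{proof}
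We may assume that $\tau^w\simeq\tau$, since otherwise $u(\tau,\sigma)=u(\tau,\one)=0$. The central character of $\tau$ then has finite order. When the Weyl elements of $G(X\oplus X^*)$ and $G(X\oplus V_0'\oplus X^*)$ exist, they represent $w$. So by (S1), the poles of $j(\tau\otimes\sigma,s)$, $j(\tau\otimes\one,s)$ and $j_0(\tau,s)$ lie at $x=\pm1$. Put $\Gamma=\pm Q^{\frac12\Z}$. By (S2) and Proposition \ref{Siegel prop}, the zeros of $j_0(\tau,s)$ lie in $\Gamma$.

Enlarge $E$ so that it contains the zeros, poles and leading coefficients of these three functions and of $j(\tau\otimes\tau^*,2s)$. Discard the finitely many $\lambda$ at which one of these numbers is not a unit. For each remaining $\lambda$, Propositions \ref{defect} and \ref{congruence} provide a product $\rho$ of $\tau_0,\dots,\tau_{k-1}$ such that, up to constants,
\begin{equation}\label{key}
\ov j(\rho\otimes\sigma,s)=\ov j_0\bigl(\rho,s-\tfrac\epsilon2\bigr)=\ov j(\rho\otimes\one,s).
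\end{equation}

1. Expand the first equality by \eqref{product BC}, take divisors in the variable $x$, and push them forward to $\Fl^{\,*}/\ov\Gamma$. The factors coming from $j(\tau\otimes\tau^*,\cdot)$ contribute zero, by \eqref{GL formula}. So does every translate of $j_0(\tau,s)$, since its divisor has degree zero and is supported on one coset of $\Gamma$. The $k$ translates of $j(\tau\otimes\sigma,s)$ all contribute the same divisor, which must therefore vanish.

As the poles of $j(\tau\otimes\sigma,s)$ lie in $\Gamma$, each of its zeros $x_0$ reduces into $\ov\Gamma$. Thus $x_0^2$ is congruent to a power of $Q$ modulo almost every $\lambda$. By (N1), $x_0\in\Gamma$. Since $Q=q^{t/r}$, this proves the first assertion. It applies equally to $\one$ in place of $\sigma$.

2. By what we have just proven, the divisor of $j(\tau\otimes\sigma,s)/j(\tau\otimes\one,s)$ is supported on $\Gamma$. Let $\phi$ be its push forward to
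$$\Gamma/Q^\Z=\{\pm1,\pm Q^{1/2}\}\simeq(\Z/2\Z)^2 .$$
Compare the outer terms of \eqref{key}. The factors coming from $j(\tau\otimes\tau^*,\cdot)$ are the same in both. Hence the push forward of $\phi$ to $\Fl^{\,*}/\langle\ov Q\rangle$ vanishes for almost all $\lambda$.

Consider the kernel of the map $\Gamma/Q^\Z\to\Fl^{\,*}/\langle\ov Q\rangle$. It is generated by $Q^{1/2}$, by $-Q^{1/2}$ or by $-1$, according to whether the order of $Q^{1/2}$ modulo $\lambda$ is odd, twice an odd number or divisible by $4$. By (N2) each case occurs for infinitely many $\lambda$. Thus $\phi$ sums to zero over the cosets of each subgroup of order $2$. All its Fourier coefficients vanish, and so $\phi=0$.

The part of the divisor of $j(\tau\otimes\sigma,s)$ which is supported on the positive real numbers is $[Q^u]+[Q^{-u}]-2[1]$, where $u=u(\tau,\sigma)$. The same holds for $\one$. The equality $\phi(Q^{1/2})=0$ is therefore the second assertion.

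3. Let $u,u_0\in\half\Z$ be non-negative and congruent modulo $\Z$, and put $m(e)=\max(u-|e|,0)-\max(u_0-|e|,0)$. Taking second differences gives
$$\sum_{e\in u_0+\Z}m(e)\bigl([Q^{e+1}]+[Q^{e-1}]-2[Q^e]\bigr)=[Q^u]+[Q^{-u}]-[Q^{u_0}]-[Q^{-u_0}].$$
Apply this to $\tau^+$ and to $\tau^-$. By \eqref{GL formula}, the two sides of \eqref{main formula} have the same divisor. By (S3) their quotient is a positive constant.
\end{proof}

\section{Appendix: A result of Ol'shanski\u\i}
We show here that $j(\tau\otimes\tau,s)$ has a pole at $s=0$ for every unitary supercuspidal representation $\tau$ of $\mgl_a$. For linear groups this is due to Ol'shanski\u\i, \cite{Ols}, whose computation we follow. Compare \cite{KLZ}.

Let $u(y)$ and $\ov u(y)$ be the upper and lower block unipotent matrices in $GL_{2a}(F)$ with off-diagonal block $y$. Let $w$ be a lift of the matrix which exchanges the two blocks. Since the identifications of Section \ref{basics} are canonical, conjugation by $w$ exchanges the two copies of $\mgl_a$. We have $u(1)=\ov u(1)\,m\,w\,\ov u(1)$, where $m$ is a lift of $\operatorname{diag}(1,-1)$. Conjugating by $(\widetilde y,1)$, where $\widetilde y$ lifts $y\in GL_a(F)$, gives
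$$u(y)=\ov u(y^{-1})\,m\,(\widetilde y,\widetilde y^{-1})\,w\,\ov u(y^{-1}).$$
Let $\pi=\tau\otimes\tau$, and let $\varphi$ be the characteristic function of the set of integral $a\times a$ matrices. Let $f$ be the vector of the representation induced from $\ov P$ which is supported on $\ov Pw\ov N$ and satisfies $f(w\,\ov u(y))=\varphi(y)v$. Then
$$J_{P|\ov P}(\pi_s)f(1)=\pi(m)\int_{GL_a(F)}\varphi(y^{-1})\,\nu(y)^s\,\bigl(\tau(\widetilde y)\otimes\tau(\widetilde y)^{-1}\bigr)v\ d^*y .$$
The matrix coefficients of $\tau(\widetilde y)\otimes\tau(\widetilde y)^{-1}$ are invariant under $y\mapsto\varpi^ny$ and have compact support modulo $\varpi^{n\Z}$. Summing a geometric series, we find that the residue of the integral at $s=0$ is a non-zero multiple of
$$\int_{GL_a(F)/\varpi^{n\Z}}\bigl(\tau(\widetilde y)\otimes\tau(\widetilde y)^{-1}\bigr)v\ d^*y .$$
By Schur's orthogonality relations this is a non-zero multiple of the image of $v$ under the exchange of the two tensor factors. Thus $J_{P|\ov P}(\pi_s)$ has a pole at $s=0$. For imaginary $s$ its adjoint is $J_{\ov P|P}(\pi_s)$, so $j(\pi,s)$ has a pole at $s=0$ as well.

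\begin{thebibliography}{99}
\bibitem{Art} Arthur J., {\it On elliptic tempered characters.} Acta Math. 171 (1993), pp. 73--138.

\bibitem{BJ} Ban D., Jantzen C., {\it The Langlands quotient theorem for finite central extensions of $p$-adic groups.} Glas. Mat. 48 (2013), pp. 313--334.

\bibitem{BZ} Bernstein I.N., Zelevinsky A.V., {\it Induced representations of reductive $p$-adic groups I.} Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977), pp. 441--472.

\bibitem{BD} Brylinski J.-L., Deligne P., {\it Central extensions of reductive groups by $K_2$.} Publ. Math. IH\'ES 94 (2001), pp. 5--85.

\bibitem{Dat} Dat J.-F., {\it $\nu$-tempered representations of $p$-adic groups I: $l$-adic case.} Duke Math. J. 126 (2005), pp. 397--469.

\bibitem{Feng} Feng T., {\it Smith theory and cyclic base change functoriality.} Forum Math. Pi 12 (2024).

\bibitem{FS} Flikkema J., Solleveld M., {\it Intertwining operators for representations of covering groups of reductive $p$-adic groups.} Preprint (2025).

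\bibitem{GG} Gan W.T., Gao F., {\it The Langlands--Weissman program for Brylinski--Deligne extensions.} Ast\'erisque 398 (2018), pp. 187--275.

\bibitem{GaSa} Gan W.T., Savin G., {\it Representations of metaplectic groups I: epsilon dichotomy and local Langlands correspondence.} Compos. Math. 148 (2012), pp. 1655--1694.

\bibitem{Gao} Gao F., {\it The Langlands--Shahidi $L$-functions for Brylinski--Deligne extensions.} Amer. J. Math. 140 (2018), pp. 83--137. See also arXiv:1410.7624.

\bibitem{GSS} Gao F., Shahidi F., Szpruch D., {\it Local coefficients and gamma factors for principal series of covering groups.} Mem. Amer. Math. Soc. 283 (2023).

\bibitem{GS} Goldberg D., Szpruch D., {\it Plancherel measures for coverings of $p$-adic $SL_2(F)$.} Int. J. Number Theory 12 (2016), pp. 1907--1936.

\bibitem{Kap} Kaplan E., {\it Doubling constructions: the complete $L$-function for coverings of the symplectic group.} Preprint (2020).

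\bibitem{KLZ} Kaplan E., Lapid E., Zou J., {\it Classification of irreducible representations of metaplectic covers of the general linear group over a non-archimedean local field.} Represent. Theory 27 (2023).

\bibitem{Lang} Langlands R.P., {\it On the functional equations satisfied by Eisenstein series.} Lecture Notes in Math. 544, Springer, 1976.

\bibitem{Li} Li W.-W., {\it La formule des traces pour les rev\^etements de groupes r\'eductifs connexes. II. Analyse harmonique locale.} Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), pp. 787--859.

\bibitem{Mc} McNamara P.J., {\it Principal series representations of metaplectic groups over local fields,} in {\it Multiple Dirichlet series, $L$-functions and automorphic forms.} Birkh\"auser, 2012.

\bibitem{MS} Meyer R., Solleveld M., {\it Resolutions for representations of reductive $p$-adic groups via their buildings.} J. Reine Angew. Math. 647 (2010), pp. 115--150.

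\bibitem{Mo} M{\oe}glin C., {\it Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands.} Contemp. Math. 614 (2014), pp. 295--336.

\bibitem{MT} M{\oe}glin C., Tadi\'c M., {\it Construction of discrete series for classical $p$-adic groups.} J. Amer. Math. Soc. 15 (2002), pp. 715--786.

\bibitem{MW} M{\oe}glin C., Waldspurger J.-L., {\it Spectral decomposition and Eisenstein series.} Cambridge University Press, 1995.

\bibitem{MuSa} Mui\'c G., Savin G., {\it Complementary series for Hermitian quaternionic groups.} Canad. Math. Bull. 43 (2000), pp. 90--99.

\bibitem{Ols} Ol'shanski\u\i\ G.I., {\it Intertwining operators and complementary series in the class of representations induced from parabolic subgroups of the general linear group over a locally compact division algebra.} Math. USSR Sb. 22 (1974), pp. 217--255.

\bibitem{Sch74} Schinzel A., {\it Primitive divisors of the expression $A^n-B^n$ in algebraic number fields.} J. Reine Angew. Math. 268/269 (1974), pp. 27--33.

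\bibitem{Sch75} Schinzel A., {\it On power residues and exponential congruences.} Acta Arith. 27 (1975), pp. 397--420.

\bibitem{Sha90} Shahidi F., {\it A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups.} Ann. of Math. 132 (1990), pp. 273--330.

\bibitem{Sil} Silberger A.J., {\it Special representations of reductive $p$-adic groups are not integrable.} Ann. of Math. 111 (1980), pp. 571--587.

\bibitem{TV} Treumann D., Venkatesh A., {\it Functoriality, Smith theory, and the Brauer homomorphism.} Ann. of Math. 183 (2016), pp. 177--228.

\bibitem{Vig} Vign\'eras M.-F., {\it Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$.} Progress in Math. 137, Birkh\"auser, 1996.

\bibitem{Wal} Waldspurger J.-L., {\it La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra).} J. Inst. Math. Jussieu 2 (2003), pp. 235--333.

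\bibitem{Zou} Zou J., {\it Simple type theory for metaplectic covers of $GL(r)$ over a non-archimedean local field.} Preprint (2023).
\end{thebibliography}
\end{document}
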